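\documentclass[a4paper,11pt]{article}
\usepackage[reqno]{amsmath}
\usepackage{amsthm,amssymb,amsfonts}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{remarks}[thm]{Remarks}
\newtheorem{example}{Example}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\B{\mathbb{B}}
\def\PP{\mathbb{P}}
\def\cP{\mathcal{P}}
\def\cY{\mathcal{Y}}
\def\Tr{\mathrm{Tr}}
\def\Re{\mathrm{Re}}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}
\title{The Gross--Pitaevskii limit of many-boson dynamics\\ without energy bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We derive the three-dimensional Gross--Pitaevskii equation from the dynamics of $N$ repulsive bosons with no assumption on the energy of the many-body state, which may be infinite. It suffices that the state has bounded variance in position and condenses on an $H^1$ function. Under the variance bound alone, every limit of the dynamics is a superposition of global solutions of the equation. Condensation also persists for a generic condensate in weighted $L^2$. The proof rests on a many-body pseudo-conformal law and on a Morawetz estimate whose weight comes from an optimal assignment problem.
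\end{abstract}

\noindent{\it Keywords}: Gross--Pitaevskii limit, Wigner measures, Morawetz estimates, Liouville equation.

\section{Introduction}
Large boson systems are expected to follow a nonlinear one-particle equation, largely regardless of how they are prepared. For the Hartree scaling, Liard \cite{L} turned this expectation into a general theorem by means of the Wigner measures of Ammari and Nier \cite{AN}; see also \cite{R}. He identifies two essential requirements. The interaction must be controlled by the kinetic energy, and the initial kinetic energy per particle must be bounded. The second one is unnecessary for bounded potentials \cite{Sp}. We show here that, for repulsive forces, the two can be dropped together, even in the Gross--Pitaevskii scaling.

The Hamiltonian in this scaling is
\begin{equation}\label{ham}
H_N=\sum_{i=1}^N-\Delta_{x_i}+\frac1N\sum_{i<j}W_N(x_i-x_j),\qquad W_N(x)=N^3W(Nx),
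\end{equation}
on the space $L^2_s(\R^{3N})$ of symmetric functions. The effective equation is
\begin{equation}\label{gp}
i\partial_tz=-\Delta z+\kappa|z|^2z,\qquad \kappa=8\pi a,
\end{equation}
where $a$ is the scattering length of $W$. Let $\gamma_N^{(k)}(t)$ be the $k$-particle density matrix of $e^{-itH_N}\Psi^{(N)}$, normalized to have trace one. Erd\H os, Schlein and Yau \cite{ESY1,ESY2} proved that
\begin{equation}\label{bec}
\gamma^{(1)}_N(0)\to|\varphi\ra\la\varphi|\quad\Longrightarrow\quad
\gamma_N^{(k)}(t)\to|z(t)\ra\la z(t)|^{\otimes k}
\end{equation}
in trace norm, where $z$ solves \eqref{gp} with $z(0)=\varphi\in H^1$, provided that
\begin{equation}\label{energy}
\la\Psi^{(N)},H_N\Psi^{(N)}\ra\le CN .
\end{equation}
Other proofs and rates of convergence were given in \cite{P,BOS,BS,BK}. To our knowledge, every derivation in this scaling assumes at least \eqref{energy}.

Condensation gives no information on $o(N)$ of the particles, and these may carry any amount of energy. Whether they can destroy the condensate is a supercritical question. Indeed, the hypothesis in \eqref{bec} is an $L^2$ statement, whereas \eqref{gp} is critical in $\dot H^{1/2}$ and its flow is not uniformly continuous on bounded sets of $L^2$ \cite{CCT}.

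Our main result, Theorem \ref{main}, applies to a class of decreasing potentials of arbitrary strength. It replaces \eqref{energy} by
\begin{equation}\label{var}\tag{\bf V}
\sup_N\Tr\big[\,|x|^2\gamma_N^{(1)}(0)\big]<\infty .
\end{equation}
This condition involves no derivative, and it holds for every state of a gas released from a bounded container. Under \eqref{var} we obtain the following.
\begin{itemize}
\item {\it Condensates in $H^1$:} the implication \eqref{bec} holds for all $\varphi\in H^1$.
\item {\it Rough condensates:} it also holds for a dense $G_\delta$ set of normalized $\varphi\in L^2(\la x\ra^2dx)$, none of which has positive Sobolev regularity.
\item {\it Arbitrary states:} every limit of the dynamics is a superposition of global solutions of \eqref{gp} with the correct initial distribution.
\end{itemize}

The main difficulty lies at $t=0$. A pseudo-conformal estimate bounds the interaction energy per particle by $Ct^{-2}$. The density matrices can therefore change at rate $t^{-1}$, which just fails to be integrable. This is the borderline case of the argument of Tsutsumi and Yajima \cite{TY}, and it leaves room for an instantaneous loss of the initial data. We gain a power of $t$ in Proposition \ref{layer}. In the regions where the gas is dense, the gain comes from a convex Morawetz weight built from optimal assignments. This is inspired by Serre's compensated integrability in gas dynamics \cite{S1,S2}, which uses the Brenier map. Two further ingredients are an adiabatic argument, which replaces the conservation of the higher moments of the energy, and a weak--strong uniqueness result for \eqref{gp} with data attained only in $L^2$.

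Several tools are borrowed. The pseudo-conformal law for \eqref{gp} is due to Ginibre and Velo \cite{GV}, and a lens transform was used for many-body dynamics by X.~Chen \cite{XC}. The interaction Morawetz estimate is due to Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT}. Versions for $N$ bodies and for hierarchies appear in \cite{GM,CPT}. We correct observables by the scattering solution in the spirit of \cite{P,BK}, and we cut off the energy as in \cite{ESY1}. The passage through a Liouville equation follows \cite{L,ALR}.

\medskip
\noindent\emph{Overview:} Section \ref{s2} contains the statements and examples. The a priori estimates are proved in Section \ref{s3}. We derive a Duhamel formula in Section \ref{s4}, pass to the limit in Section \ref{s5}, and solve the limiting equation in Section \ref{s6}. Facts about Wigner measures and continuity equations are collected in Appendices \ref{appA} and \ref{appB}.

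\section{Preliminaries and results}\label{s2}
We write $\|\cdot\|$ for $L^2$ norms and operator norms, $\la x\ra=(1+|x|^2)^{1/2}$, $X=(x_1,\dots,x_N)$ and $x_{ij}=x_i-x_j$. Scalar products are antilinear on the left. The closed unit ball $\B$ of $L^2(\R^3)$ carries the weak topology. Constants never depend on $N$.

\medskip
\noindent\textit{General framework:} We write \eqref{ham} as $H_N=T+U$ with $T=-\Delta_X$, and we set $\widetilde W(x)=|x||\nabla W(x)|$.

\medskip
\noindent{\bf Assumption (A1):} \emph{$W\in C_0^\infty(\R^3)$ is radial, non-increasing in $|x|$, and $W(0)>0$.}

\smallskip
\noindent{\bf Assumption (A2):} \emph{$\int_{\{W>0\}}W^{1+\delta}\,\widetilde W^{-\delta}dx<\infty$ for some $\delta\in(0,1/2)$.}

\medskip
\noindent The second assumption excludes plateaus. Both hold for $W=c\,e^{-1/(1-|x|^2)}1_{|x|<1}$ with any $c>0$. Let $f$ solve $(-2\Delta+W)f=0$ with $f\to1$ at infinity. Then $f$ is smooth and equals $1-a/|x|$ outside the support of $W$.

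\medskip
\noindent\textit{The mean-field dynamics:} Put $J_t=x+2it\nabla$ and $\cY_t=\{z\in L^2:J_tz\in L^2\}$. For $t>0$, the unitary map
\[
(\Lambda_t\psi)(x)=t^{-3/2}e^{i|x|^2/4t}\psi(x/t)
\]
satisfies $J_t\Lambda_t=2i\Lambda_t\nabla$. The Sobolev and Hardy inequalities therefore give
\begin{equation}\label{hardy}
t\|z\|_{6}+t\,\big\||\cdot-y|^{-1}z\big\|\lesssim\|J_tz\|,\qquad y\in\R^3.
\end{equation}
In the time variable $s=-1/t$, the function $\psi=\Lambda_t^{-1}z$ solves $i\partial_s\psi=-\Delta\psi+\kappa|s||\psi|^2\psi$. The subcritical $H^1$ theory applies to this equation \cite{Caz}, and it yields the pseudo-conformal law
\begin{equation}\label{pcl}
\frac{d}{dt}\big(\|J_tz\|^2+2\kappa t^2\|z\|_4^4\big)=-2\kappa t\|z\|_4^4 .
\end{equation}
Hence \eqref{gp} has a continuous flow $\Phi(t,s):\cY_s\to\cY_t$ for all $s,t>0$, which preserves the $L^2$ norm.

For $\varphi\in H^1$ we denote the usual global solution by $\Phi(t,0)\varphi$. If also $x\varphi\in L^2$, then $\|J_t\Phi(t,0)\varphi\|\le\|x\varphi\|$ and $\Phi(t,0)\varphi=\Phi(t,s)\Phi(s,0)\varphi$.

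Weakly continuous distributional solutions of \eqref{gp} are unique in $L^\infty_tL^2\cap L^4_tL^6$. This follows, on short intervals, from the endpoint Strichartz estimate \cite{KT} and the bound
\[
\big\||z|^2z-|u|^2u\big\|_{L^2_tL^{6/5}}\lesssim\big(\|z\|_{L^4_tL^6}^2+\|u\|_{L_t^4L^6}^2\big)\|z-u\|_{L_t^\infty L^2}.
\]

\begin{dfn}
A \emph{regularizing solution} of \eqref{gp} is a continuous map $z:[0,\infty)\to\B$ such that $z(1)\in\cY_1$, $z(t)=\Phi(t,1)z(1)$ for $t>0$, and, for some $\varepsilon\in(0,1)$,
\begin{equation}\label{reg}
\sup_{t>0}\|J_tz(t)\|+\int_0^1\!\!\int_{\R^3}t^{1-\varepsilon}\la x\ra^{-6}|z|^4\,dx\,dt<\infty .
\end{equation}
\end{dfn}
The equation for $t>0$, the bound \eqref{reg} and the Cauchy--Schwarz inequality imply
\begin{equation}\label{holder}
|\la\xi,z(t)-z(s)\ra|\le C_z\big(\|\Delta\xi\|+\|\la x\ra^3\xi\|_\infty\big)\,t^{\varepsilon/2},\qquad0<s<t\le1,\quad \xi\in C_0^\infty .
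\end{equation}
So the weak limit $z(0)$ exists automatically, and $z$ solves the Cauchy problem in the sense of distributions.

\medskip
\noindent\textit{The Wigner measures:} A sequence of normalized vectors $\Psi^{(N)}\in L^2_s(\R^{3N})$ has the unique Wigner measure $\mu$ if
\begin{equation}\label{wig}
\lim_{N\to\infty}\Tr[\gamma_N^{(k)}B]=\int_\B\la z^{\otimes k},Bz^{\otimes k}\ra\,d\mu(z)
\end{equation}
for all $k$ and all compact operators $B$ on $L^2(\R^{3k})$. Here $\mu$ is a probability measure on $\B$ which is invariant under $z\mapsto e^{i\theta}z$. Every sequence has a subsequence with this property, and the definition agrees with the one through Weyl operators \cite{AN,LNR}.

\subsection{Results}
\begin{thm}\label{main}
Assume {\rm(A1)--(A2)}. Let $\Psi^{(N)}\in L^2_s(\R^{3N})$ be normalized vectors which satisfy \eqref{var} and have the unique Wigner measure $\mu_0$.
\begin{itemize}
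\item[(i)] Every subsequence has a further subsequence along which $e^{-itH_N}\Psi^{(N)}$ has a unique Wigner measure $\mu_t$ for all $t\ge0$. There is a probability measure $\PP$ on the regularizing solutions of \eqref{gp} under which $z(t)$ has law $\mu_t$ for all $t\ge0$.
\item[(ii)] Suppose that $\mu_0$ is carried by $\{\varphi\in H^1:\|\varphi\|=1\}$. Then for every $t\in\R$ the whole sequence has the unique Wigner measure $\Phi(t,0)_\sharp\mu_0$, and
\[
\gamma_N^{(k)}(t)\longrightarrow\int|\Phi(t,0)\varphi\ra\la\Phi(t,0)\varphi|^{\otimes k}\,d\mu_0(\varphi)
\]
in trace norm, locally uniformly in $t$. In particular \eqref{bec} holds for every normalized $\varphi\in H^1$.
\end{itemize}
\end{thm}

\begin{cor}\label{generic}
Assume {\rm(A1)--(A2)}, and give $\mathcal X=\{\varphi:\|\varphi\|=1,\ x\varphi\in L^2\}$ the distance $\|\la x\ra(\varphi-\varphi')\|$. There is a dense $G_\delta$ set $\mathcal G\subset\mathcal X$, disjoint from $\bigcup_{s>0}H^s$, with the following property. For each $\varphi\in\mathcal G$ there is a regularizing solution $z$ with $z(0)=\varphi$ such that \eqref{bec} holds for all $t\geq0$ and all sequences satisfying \eqref{var}.
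\end{cor}

\begin{remarks}\ \\
1) The proofs apply unchanged to wave functions with values in an auxiliary Hilbert space. By purification, the results therefore hold for mixed states.\\
2) Neither of \eqref{energy} and \eqref{var} implies the other. Our class of potentials is smaller than that of \cite{ESY2}, since we need the force to be repulsive.\\
3) We do not know whether \eqref{var} can be removed. In (i) we do not claim that $\mu_0$ determines $\PP$.
\end{remarks}

\subsection{Examples}
\begin{example}[An arbitrary excited cloud]
Let $\varphi\in H^1\cap\mathcal X$ and $n=o(N)$. Let $\Theta$ be any state of $n$ bosons which is supported in a fixed ball and orthogonal to $\varphi$ in each variable. Theorem \ref{main}(ii) applies to the normalized symmetrization of $\varphi^{\otimes(N-n)}\otimes\Theta$. Thus the cloud does not affect the limiting dynamics, however dense or energetic it is.
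\end{example}

\begin{example}[Release from a box at positive temperature]
Take the canonical Gibbs state of the ideal Bose gas in the unit cube with Dirichlet conditions, at a temperature $\vartheta$ with $N^{2/5}\ll\vartheta\ll N^{2/3}$. It has $O(\vartheta^{3/2})=o(N)$ excited particles. Its energy is of order $\vartheta^{5/2}\gg N$, so \eqref{energy} fails. By Theorem \ref{main}(ii), its evolution under $H_N$ is described by \eqref{gp}, with the lowest Dirichlet eigenfunction as initial datum.
\end{example}

\section{Properties of the quantum dynamics}\label{s3}
Let $\Psi_t$ be a normalized symmetric solution of $i\partial_t\Psi_t=H_N\Psi_t$, and write $\E_t[O]=\la\Psi_t,O\Psi_t\ra$. The pseudo-conformal energy per particle is the operator
\[
\cP_t=\frac1N\Big(\sum_iJ_{t,i}^2+4t^2U\Big),\qquad
\E_t[\cP_t]=\|J_{t,1}\Psi_t\|^2+2t^2\,\tfrac{N-1}{N}\,\E_t[W_N(x_{12})].
\]
We call a sequence of solutions \emph{controlled from $t_0\ge0$} if the $\Psi_t$ are Schwartz functions and $\sup_N\E_{t_0}[\cP_{t_0}]<\infty$. The dynamics is unitary and preserves the Schwartz class. By density we may therefore assume that the sequence in Theorem \ref{main} is controlled from $0$.

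\subsection{A pseudo-conformal estimate}
Let $G$ be a smooth real function on $\R^{3N}$ with polynomially bounded derivatives, and put
\[
M_G(t)=\E_t[G]-t\frac d{dt}\E_t[G]=\E_t[G-X\cdot\nabla G]+\Re\sum_i\la(\nabla_iG)\Psi_t,J_{t,i}\Psi_t\ra .
\]
The virial identity reads
\begin{equation}\label{virial}
-M_G'(t)=t\Big(4\la\nabla\Psi_t,(\nabla^2G)\nabla\Psi_t\ra+\E_t[-\Delta^2G+\Pi_G]\Big),
\end{equation}
where, by (A1),
\[
\Pi_G=-2\nabla G\cdot\nabla U=\frac2N\sum_{i<j}|\nabla W_N(x_{ij})|\,\frac{x_{ij}}{|x_{ij}|}\cdot(\nabla_iG-\nabla_jG).
\]
If $G$ is convex and symmetric under permutations, then $\Pi_G\ge0$. To see this, apply the monotonicity of $\nabla G$ to $X$ and to the configuration with $x_i$ and $x_j$ exchanged.

We call such a convex symmetric $G$ a \emph{weight of size $K$} if $N|\nabla_iG|\le K$ and $|G-X\cdot\nabla G|\le K$. In that case
\begin{equation}\label{Mbound}
|M_G(t)|\le K\big(1+\E_t[\cP_t]^{1/2}\big).
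\end{equation}
For $0<s\le1$ let $d_s(x)=(|x|^2+s^2)^{1/2}$ and $k_s=s^4d_s^{-7}$, so that $-\Delta^2d_s=15k_s$. With $\widetilde W_N=N^3\widetilde W(N\cdot)$ we have $W_N+\widetilde W_N\le C_0k_{1/N}$.

\begin{prop}\label{pc}
For a sequence controlled from $t_0$, all $t\ge t_0$ and all $s\in(0,1]$,
\begin{equation}\label{apriori}
\E_t[\cP_t]\le C,\qquad\int_{t_0}^\infty t\,\E_t[k_s(x_{12})]\,dt\le C,\qquad
\int_{t_0}^\infty t\,\E_t\big[|x_{12}|^{-2}1_{|x_{12}|\le s}\big]dt\le Cs .
\end{equation}
Moreover, for every weight $G$ of size $K$ and every bounded interval $I\subset[t_0,\infty)$,
\begin{equation}\label{mor}
\int_It\,\E_t[-\Delta^2G+\Pi_G]\,dt\le CK .
\end{equation}
\end{prop}
\begin{proof}
For $G=|X|^2/N$ we have $\E_t[\cP_t]=M_G(t)+4t^2\E_t[H_N]/N$. By \eqref{virial} and conservation of energy,
\[
\frac d{dt}\E_t[\cP_t]\le\frac{8t}N\E_t[U]\le4C_0t\,\E_t[k_{1/N}(x_{12})].
\]
The average $G_s$ of $d_s(x_{ij})$ over all pairs is a weight of size $2$, and $M_{G_s}'\le-60t\,\E_t[k_s(x_{12})]$. Hence $\E_t[\cP_t]+C_0M_{G_{1/N}}(t)$ is non-increasing. Together with \eqref{Mbound}, this gives the first bound in \eqref{apriori}.

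Now \eqref{mor} follows from \eqref{virial} and \eqref{Mbound}. Applied to $G_s$, it gives the second bound. The third follows from the second, because $|x|^{-2}1_{|x|\le s}\lesssim\sum_{j\ge0}2^{-j}s\,k_{2^{-j}s}(x)$.
\end{proof}

\subsection{The initial layer}
The interaction near a point $y\in\R^3$ is measured by
\[
F_y(t)=\Big\|1_{|x_2-y|\le2}\int W_N(x_{12})|\Psi_t(X)|\,dx_1\Big\|_{L^2(dx_2\cdots dx_N)} .
\]
The Cauchy--Schwarz inequality gives
\begin{equation}\label{Ftriv}
F_y(t)^2\lesssim\min\big(N^3,\ \E_t[W_N(x_{12})]\big)\lesssim\min(N^3,t^{-2}).
\end{equation}
The following improvement is the central estimate of the paper.

\begin{prop}\label{layer}
There is $\varepsilon_0\in(0,1)$ such that, for every sequence controlled from $0$,
\[
\int_\tau^{2\tau}t\,F_y(t)^2\,dt\le C\la y\ra\,(\tau+N^{-1})^{\varepsilon_0},\qquad0<\tau\le1,\quad y\in\R^3 .
\]
\end{prop}
\begin{proof}
Let $\ell$ be the inverse of an integer with $N^{-1/5}\le\ell\le\ell_0$, where $\ell_0$ is a small constant. Call $(x_2,\dots,x_N)$ \emph{dense} if
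\[
\#\{j\ge3:|x_j-x_2|\le\ell\}\ge\ell^2N,
\]
and \emph{dilute} otherwise. Split $F_y^2=F_{\rm den}^2+F_{\rm dil}^2$ accordingly. Below, $\ell^{-C}$ denotes a fixed negative power of $\ell$.

\medskip
\noindent{\bf The assignment weight.} Let $n=\ell^{-3}$ and let $p_1,\dots,p_n$ be the points of $\ell\Z^3\cap[0,1)^3$. Define
\[
\Gamma_0(s_1,\dots,s_n)=\frac1n\max_{\sigma}\sum_{b=1}^ns_b\cdot p_{\sigma(b)},
\]
where $\sigma$ runs over all permutations. This function is symmetric, convex and positively homogeneous of degree one, and $|\nabla_b\Gamma_0|\le\sqrt3/n$. Let $g_\ell$ be the centered Gaussian density on $\R^3$ with covariance $\ell^2\mathrm{Id}$. Set $\Gamma=\Gamma_0*g_\ell^{\otimes n}$, $\rho_X=N^{-1}\sum_i\delta_{x_i}$ and
\[
G_{\rm den}(X)=\int\Gamma\,d\rho_X^{\otimes n}=N^{-n}\sum_{i_1,\dots,i_n}\Gamma(x_{i_1},\dots,x_{i_n}).
\]
Then $G_{\rm den}$ is a weight of size $O(1)$, since homogeneity gives $|\Gamma-\sum_bs_b\cdot\nabla_b\Gamma|\lesssim\ell$. Each term of the sum depends on at most $n$ particles, so $|\Delta^2G_{\rm den}|\le\ell^{-C}$.

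For $S=(s_2,\dots,s_n)$ put $\phi_S(x)=n\Gamma_0(x,S)$. Let $\phi^X$ be the expectation of $g_\ell*\phi_S$ when the $s_b$ are independent with law $\rho_X*g_\ell$. This is a convex function on $\R^3$, and $\nabla_iG_{\rm den}(X)=N^{-1}\nabla\phi^X(x_i)$. Consequently
\[
\E_t[\Pi_{G_{\rm den}}]=\tfrac{N-1}N\,\E_t[\widetilde W_N(x_{12})\,q],\qquad
q(X)=\int_0^1e\cdot\nabla^2\phi^X(x_2+\theta x_{12})\,e\;d\theta\ge0,
\]
where $e=x_{12}/|x_{12}|$. By \eqref{mor},
\begin{equation}\label{press}
\int_\tau^{2\tau}t\,\E_t[\widetilde W_N(x_{12})\,q]\,dt\lesssim1+\ell^{-C}\tau^2 .
\end{equation}

We claim that
\begin{equation}\label{spread}
\rho_X(\{|\cdot-x|\le\ell\})\ge\ell^2\quad\Longrightarrow\quad\Delta\phi^X(x)\ge c\,\ell^{-1/3}.
\end{equation}
Under the hypothesis, the number of $s_b$ within distance $2\ell$ of $x$ is binomial with mean $\gtrsim1/\ell$. With probability at least $1/2$ it exceeds $c/\ell$. Fix such an $S$ and an optimal assignment for $(x,S)$. Let $p$ be the target of $x$. The targets of the nearby points $s_b$ are distinct points of $\ell\Z^3$. Hence one of these $s_b$ has a target $p'$ with $|p'-p|\ge c\,\ell^{2/3}$.

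The function $\psi(h)=\phi_S(x+h)-\phi_S(x)-h\cdot p$ is convex and vanishes at $0$. We may keep the assignment, or exchange the targets $p$ and $p'$. These two choices give
\[
\psi(h)\ge\max\big(0,\ (h+x-s_b)\cdot(p'-p)\big).
\]
Gaussian integration by parts and the inequality $h\cdot\nabla\psi\ge\psi$ now yield
\[
\Delta(g_\ell*\phi_S)(x)=\ell^{-2}\int h\cdot\nabla\psi\;g_\ell\,dh\ge\ell^{-2}|p'-p|\int(h_1-2\ell)_+\,g_\ell\,dh\ge c\,\ell^{-1/3}.
\]
For the remaining $S$ the left side is non-negative. This proves \eqref{spread}.

\medskip
\noindent{\bf The term $F_{\rm den}$.} Let $A=\nabla^2\phi^{X'}(x_2)\ge0$ with $X'=(x_2,x_2,x_3,\dots,x_N)$. This matrix does not depend on $x_1$. The second and third derivatives of $g_\ell*\phi_S$ are $O(\ell^{-1})$ and $O(\ell^{-2})$. Replacing $X$ by $X'$ changes the law of $S$ by $O(n/N)$ in total variation. Therefore $|q-e\cdot Ae|\le C\ell^{-4}/N\le1$ on the support of $W_N(x_{12})$.

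At a dense configuration, \eqref{spread} gives $\Tr A\ge c\,\ell^{-1/3}$. Since $\delta<1/2$, it follows that $\int_{S^2}(e\cdot Ae)^{-\delta}de\lesssim\ell^{\delta/3}$. By the Cauchy--Schwarz inequality and (A2),
\begin{align*}
\Big(\int W_N|\Psi_t|\,dx_1\Big)^2&\le\int\frac{W_N^{1+\delta}}{(\widetilde W_N\,e\cdot Ae)^{\delta}}\,dx_1\int W_N^{1-\delta}(\widetilde W_N\,e\cdot Ae)^\delta|\Psi_t|^2dx_1\\
&\lesssim\ell^{\delta/3}\int\big(W_N+\widetilde W_N(1+q)\big)|\Psi_t|^2dx_1 .
\end{align*}
With \eqref{apriori} and \eqref{press} we obtain
\begin{equation}\label{den}
\int_\tau^{2\tau}t\,F_{\rm den}^2\,dt\lesssim\ell^{\delta/3}+\ell^{-C}\tau^2 .
\end{equation}

\medskip
\noindent{\bf The term $F_{\rm dil}$.} We localize the interaction Morawetz weight. Let $0\le\eta\le1$ be the square of a smooth function, with $\eta=1$ on $\{|x|\le1/4\}$ and $\eta=0$ on $\{|x|\ge1/2\}$. For $\nu\in\frac\ell{10}\Z^3$ with $|\nu-y|\le3$, put $\eta_\nu=\eta((\cdot-\nu)/\ell)$. Define
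\[
m_\nu=\frac1N\sum_i\eta_\nu(x_i),\qquad Q_\nu=\frac1{N^2}\sum_{i\ne j}\eta_\nu(x_i)\eta_\nu(x_j)\,d_{1/N}(x_{ij}),
\]
and
\[
G_{\rm dil}=\sum_\nu\alpha(m_\nu)Q_\nu,\qquad\alpha(m)=\frac{\ell^2}{\ell^2+m}.
\]
Let dots denote derivatives in a direction $(\xi_1,\dots,\xi_N)$, and put $|\xi|_\nu^2=N^{-1}\sum_{|x_i-\nu|\le\ell}|\xi_i|^2$. We have $|\nabla\eta_\nu|\lesssim\ell^{-1}\eta_\nu^{1/2}$. The function $d_{1/N}$ is convex and $1$-Lipschitz, and it is $O(\ell)$ in the terms of $Q_\nu$. Hence
\[
|\dot m_\nu|\lesssim\ell^{-1}m_\nu^{1/2}|\xi|_\nu,\qquad|\ddot m_\nu|\lesssim\ell^{-2}|\xi|_\nu^2,
\]
\[
Q_\nu\lesssim\ell m_\nu^2,\qquad|\dot Q_\nu|\lesssim m_\nu^{3/2}|\xi|_\nu,\qquad\ddot Q_\nu\ge-C\ell^{-1}m_\nu|\xi|_\nu^2 .
\]
Moreover $|\alpha^{(j)}(m)|\lesssim\ell^2m^{-j-1}$, and the balls around the points $\nu$ have bounded overlap. It follows that
\[
\ddot G_{\rm dil}\ge-\frac{C\ell}N\sum_{|x_i-y|\le4}|\xi_i|^2,\qquad0\le G_{\rm dil}\lesssim\ell^3,\qquad N|\nabla_iG_{\rm dil}|\lesssim\ell^2\,1_{|x_i-y|\le4}.
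\]
Thus $G_{\rm dil}+C'\ell N^{-1}\sum_i\la x_i-y\ra$ is a weight of size $O(\ell\la y\ra)$ if $C'$ is large enough.

Let $b=\sum_\nu\alpha(m_\nu)\eta_\nu(x_1)\eta_\nu(x_2)$, and expand $\Delta_X^2(b\,d_{1/N}(x_{12}))$ by the Leibniz rule. The term with four derivatives on $d_{1/N}$ equals $-60\,b\,k_{1/N}$. The derivatives of $d_{1/N}$ of order at most three are $O(1+|x_{12}|^{-2})$ on the support of $b$. In the derivatives of $b$, each sum over a particle index $i\ge3$ comes with a factor $1/N$. So the other terms are at most $\ell^{-C}(1+|x_{12}|^{-2})$.

The last bound in \eqref{apriori}, with $s=\tau^{2/3}$, gives $\int_\tau^{2\tau}t\,\E_t[1+|x_{12}|^{-2}]\,dt\lesssim\tau^{2/3}$. By \eqref{mor},
\[
\int_\tau^{2\tau}t\,\E_t[b\,k_{1/N}(x_{12})]\,dt\lesssim\ell\la y\ra+\ell^{-C}\tau^{2/3}.
\]
Consider a dilute configuration with $|x_2-y|\le2$ and $W_N(x_{12})\ne0$. The point $\nu$ nearest to $x_2$ has $\eta_\nu(x_1)=\eta_\nu(x_2)=1$ and $m_\nu\le2\ell^2$. Hence $b\ge1/3$, and the Cauchy--Schwarz inequality gives
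\begin{equation}\label{dil}
\int_\tau^{2\tau}t\,F_{\rm dil}^2\,dt\lesssim\ell\la y\ra+\ell^{-C}\tau^{2/3}.
\end{equation}

Finally, add \eqref{den} and \eqref{dil}, with $\ell$ between $(\tau+N^{-1})^c$ and twice this number for a small $c>0$. If this $\ell$ exceeds $\ell_0$, the proposition already follows from \eqref{Ftriv}.
\end{proof}

\subsection{Propagation of spectral bounds}
Proposition \ref{pc} controls only the first moment of $\cP_t$. This is too weak to place the limiting paths in the uniqueness class $L^4_tL^6$. The next result supplies what is missing.

\begin{prop}\label{adiab}
Let $0<t_0<t_1$, $M\ge1$ and $h_t=1+\cP_t$. There is $M'$ such that every sequence of Schwartz solutions with $\|1(h_{t_0}>M)\Psi_{t_0}\|\to0$ satisfies $\|1(h_t>M')\Psi_t\|\to0$ for all $t\in[t_0,t_1]$.
\end{prop}
\begin{proof}
We conjugate by $\Lambda_t^{\otimes N}$ and keep the same notation. Then
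\[
i\partial_t\Psi_t=\frac N{4t^2}(h_t-1)\Psi_t,\qquad h_t=1+\frac4N\Big(-\Delta_X+\sum_{i<j}t^2N^2W(Ntx_{ij})\Big).
\]
We first show that $\pm h_t'\le C_1h_t$ and $\pm h_t''\le C_1h_t$ on $[t_0,t_1]$. After a dilation by $N$, it suffices to prove for fixed $r,R>0$ that
\begin{equation}\label{cells}
\sum_{i<j}1_{|x_{ij}|\le R}\le C\Big(-\Delta_X+\sum_{i<j}1_{|x_{ij}|\le r}\Big).
\end{equation}
Let $e(n)$ be the Neumann ground state energy of the operator in parentheses for $n$ particles in a cube of side $10R$. It is positive for every $n\ge2$. Dividing the cube into cells of diameter at most $r$ shows that $e(n)\ge cn^2-n$. Hence $e(n)\ge c'n(n-1)$. Neumann bracketing, followed by an average over translations of the grid of cubes, gives \eqref{cells}.

Put $\lambda_t=e^{C_1(t-t_1)}$, $S=\lambda_th_t^{-1}$ and $Q=1-S$. Then $0\le Q\le1$ and $S'\ge0$, and $S'$, $S''$ are bounded uniformly in $N$. For $Z=Q^iS'Q^{j-1}$ we have
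\[
Q^iS'Q^j-Q^{i+1}S'Q^{j-1}=[S,Z]=-[h_t,\lambda_th_t^{-1}Zh_t^{-1}].
\]
Therefore, for odd $m=2n+1$,
\[
(Q^m)'=-m\,Q^nS'Q^n+[h_t,Y],\qquad\|Y\|+\|Y'\|\le C_m .
\]
The first term is non-positive. The expectation of the second has time integral $O(C_m/N)$, because
\[
\frac d{dt}\E_t[4t^2Y]=\E_t[(4t^2Y)']+iN\,\E_t\big[[h_t,Y]\big].
\]
Since $Q$ commutes with $h_t$, we conclude that $\limsup_N\E_t[Q^m]\le(1-\lambda_{t_0}/M)^m$. On the range of $1(h_t>M')$ we have $Q\ge1-1/M'$. Take $M'=2M/\lambda_{t_0}$ and let $m\to\infty$.
\end{proof}

\section{Duhamel's formula}\label{s4}
Consider a sequence controlled from $t_0\geq0$. A \emph{test operator} is an operator
\[
B=|\xi_1\otimes\dots\otimes\xi_k\ra\la\eta_1\otimes\dots\otimes\eta_k|,\qquad\xi_l,\eta_l\in C_0^\infty(\R^3),
\]
acting on the first $k$ variables. For $2\le j\le k+1$ we put
\[
I_{B,j}(t)=\la B\Psi_t,W_N(x_{1j})\Psi_t\ra .
\]

\subsection{Commutator computation}
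Let $\chi$ be smooth and radial, with $\chi=1$ on $\{|x|\le1\}$ and $\chi=0$ on $\{|x|\ge2\}$. Fix $r\in(0,1/3)$ and define
\[
\omega(x)=N\big(1-f(Nx)\big)\chi(x/r).
\]
For large $N$ we have $|\omega|\lesssim(|x|+N^{-1})^{-1}$, $|\nabla\omega|\lesssim|x|^{-2}$ and
\begin{equation}\label{scat}
(-2\Delta+N^{-1}W_N)\,\omega=W_N-V_r .
\end{equation}
Here $V_r=r^{-3}V(\cdot/r)$, and $V\in C_0^\infty$ is equal to $2a\Delta(\chi/|x|)$ away from the origin. The divergence theorem gives $\int V=8\pi a=\kappa$.

\begin{lm}\label{corr}
For $\theta\in C_0^\infty((t_0,\infty))$ there is $C$, independent of $r$, such that
\[
\limsup_N\Big|\int\theta(t)\Big(I_{B,j}(t)-\la B\Psi_t,V_r(x_{1j})\Psi_t\ra\Big)dt\Big|\le C\sqrt r .
\]
\end{lm}
\begin{proof}
Write $\omega=\omega(x_{1j})$ and $\Psi=\Psi_t$. Integrating first in $x_1$ shows that $\|\omega B\|\lesssim\sqrt r$. We have
\[
i\frac d{dt}\la\omega B\Psi,\Psi\ra=\la[H_N,\omega B]\Psi,\Psi\ra,
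\]
so the integral of the right side against $\theta$ is $O(\sqrt r)$. By \eqref{scat},
\begin{align*}
[H_N,\omega B]={}&(W_N-V_r)(x_{1j})B+\omega[T,B]-2\nabla\omega\cdot(\nabla_1-\nabla_j)B\\
&+\frac1N\sum_{(l,m)\ne(1,j)}W_N(x_{lm})\,\omega B-\frac1N\sum_{(l,m)}\omega B\,W_N(x_{lm}).
\end{align*}
The sums run over the $O(N)$ pairs with $l\le k$ and $l<m$. We estimate the last four terms.

The commutator $[T,B]$ is a finite sum of test operators, so $\|\omega[T,B]\|\lesssim\sqrt r$. The gradient term contributes at most
\[
2\,\big\||\nabla\omega|^{1/2}(\nabla_1-\nabla_j)B\Psi\big\|\;\big\||\nabla\omega|^{1/2}\Psi\big\| .
\]
The second factor is bounded by \eqref{hardy} and \eqref{apriori}. In the first factor $x_j$ stays in a bounded set, where $\nabla_j$ is controlled by $J_{t,j}$. Since $\int|\nabla\omega|\,dx_1\lesssim r$, this factor is $O(\sqrt r)$.

For the two sums we use $\E_t[W_N(x_{12})]\le C$ and the Cauchy--Schwarz inequality. It remains to bound
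\[
\|W_N(x_{lm})^{1/2}\omega B\Psi\|^2\qquad\text{and}\qquad\|W_N(x_{lm})^{1/2}B^*\omega\Psi\|^2 .
\]
The second quantity is $\lesssim\|B^*\omega\|^2\lesssim r$, by integration in $x_l$. In the first, suppose that at least two of the variables $x_1,\dots,x_k$ occur in $W_N(x_{lm})\omega(x_{1j})^2$. Integrating two of them gives the bound $C\|W_N\|_1\|\omega\|_2^2\lesssim r$. The only other case is $l=1$, $j=k+1<m$. Then integration in $x_1$ gives the bound
\[
C\,\E_t[(W_N*\omega^2)(x_{jm})]\lesssim\E_t\big[|x_{12}|^{-2}1_{|x_{12}|\le3r}\big].
\]
By \eqref{apriori}, its integral over the support of $\theta$ is $O(r)$.
\end{proof}

\subsection{Integral equation}
By the symmetry of $\Psi_t$,
\begin{equation}\label{duh}
\begin{aligned}
\E_{t}[B]-\E_{s}[B]=i\int_s^{t}\E_{t'}\Big[[T,B]&+\frac{N-k}N\sum_{l\le k}[W_N(x_{l,k+1}),B]\\
&+\frac1N\sum_{l<m\le k}[W_N(x_{lm}),B]\Big]dt'.
\end{aligned}
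\end{equation}
After relabeling, each interaction term is a combination of quantities $I_{B',j}$ and their conjugates, for test operators $B'$. The support of $\xi_1$ is covered by finitely many unit balls. If $\mathcal C$ is the set of their centers, then for large $N$
\begin{equation}\label{IF}
|I_{B,j}(t)|\le C_B\sum_{y\in\mathcal C}F_y(t).
\end{equation}

\section{Convergence arguments}\label{s5}
\subsection{Convergence of the interaction terms}
\begin{prop}\label{conv}
Consider a sequence controlled from $t_0$, and suppose that $\Psi_t$ has the unique Wigner measure $\mu_t$ for every $t\ge t_0$. Then
\begin{equation}\label{fatou}
\int\|J_tz\|^2d\mu_t\le C,\qquad\int_{t_0}^\infty t\int\|z\|_4^4\,d\mu_t\,dt\le C .
\end{equation}
In the sense of distributions on $(t_0,\infty)$, and with $\delta_0$ the Dirac mass,
\[
I_{B,j}(t)\longrightarrow\kappa\int\la Bz^{\otimes(k+1)},\delta_0(x_{1j})z^{\otimes(k+1)}\ra\,d\mu_t(z)\qquad\text{if }j=k+1,
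\]
\[
I_{B,j}(t)\longrightarrow\kappa\int\la Bz^{\otimes k},\delta_0(x_{1j})z^{\otimes k}\ra\,d\mu_t(z)\qquad\text{if }j\le k.
\]
\end{prop}
\begin{proof}
The bounds \eqref{fatou} follow from \eqref{apriori}, Lemma \ref{wigner}(i) and Fatou's lemma, since $k_s\to c\,\delta_0$ as $s\to0$.

We first prove the two limits with $V_r$ in place of both $W_N$ and $\kappa\delta_0$. For $j\le k$ this is \eqref{wig}. For $j=k+1$, the operator $B^*V_r(x_{1j})$ localizes $x_j$ to a ball $\{|x|\le R\}$. Inserting the projection $1(J_{t,j}^2\le L)$ on its right costs $O(L^{-1/2})$ on both sides, by \eqref{apriori} and \eqref{fatou}. The resulting operator is compact. To see this, write $V_r$ as a Fourier integral and use that $1_{|x|\le R}1(J_t^2\le L)$ is compact for $t>0$. Now apply \eqref{wig} and let $L\to\infty$.

It remains to let $r\to0$. On the quantum side we use Lemma \ref{corr}. On the classical side the integrands converge for $z\in L^2\cap L^4$ and are bounded by $C(1+\|z\|_4^2)$, so \eqref{fatou} allows dominated convergence.
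\end{proof}

\subsection{Existence of Wigner measures for all times}
A \emph{cylindrical polynomial} is a polynomial in finitely many functions $\la\xi,z\ra$, with $\xi\in C_0^\infty$, and their conjugates.

\begin{prop}\label{extract}
Every sequence controlled from $t_0\ge0$ has a subsequence along which $\Psi_t$ has a unique Wigner measure $\mu_t$ for all $t\ge t_0$. The limit \eqref{wig} is locally uniform on $[t_0,\infty)$, and $t\mapsto\mu_t$ is weakly continuous there. For every cylindrical polynomial $b$,
\begin{equation}\label{liou}
\frac d{dt}\int b\,d\mu_t=\int Db(z)\big[i\Delta z-i\kappa|z|^2z\big]\,d\mu_t(z)
\end{equation}
in the sense of distributions on $(t_0,\infty)$.
\end{prop}
\begin{proof}
By \eqref{duh}, \eqref{IF} and \eqref{Ftriv}, the functions $\E_t[B]$ are uniformly Lipschitz away from $t=0$. If $t_0=0$, we use \eqref{Ftriv} on $[0,N^{-2}]$ and Proposition \ref{layer} on the later dyadic intervals. For $t\le1$ this gives
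\[
\int_0^tF_y(s)\,ds\le C_y\big(t^{\varepsilon_0/2}+N^{-\varepsilon_0/2}\log N+N^{-1/2}\big).
\]
So the functions $\E_t[B]$ are equicontinuous on $[t_0,\infty)$ in both cases. Countably many test operators span a dense set of compact operators. Ascoli's theorem and a diagonal argument now give the subsequence and the continuity.

For $b(z)=\la z^{\otimes k},Bz^{\otimes k}\ra$, equation \eqref{liou} follows from \eqref{duh} and Proposition \ref{conv}. For a monomial with unequal degrees in $z$ and $\bar z$, both sides vanish by phase invariance.
\end{proof}

\section{The Liouville equation}\label{s6}
\subsection{Properties of the measure-valued solutions}
Let the sequence be controlled from $0$, and let $(\mu_t)_{t\ge0}$ be given by Proposition \ref{extract}.

\begin{prop}\label{transport}
For $0<t_0<t_1$ one has $\mu_{t_1}=\Phi(t_1,t_0)_\sharp\mu_{t_0}$.
\end{prop}
\begin{proof}
For large $M$, normalize $1(h_{t_0}\le M)\Psi_{t_0}$ and approximate it within $o(1)$, in the graph norm of $h_{t_0}$, by a normalized symmetric Schwartz function. Let $\Psi^M_t$ be the solution with this value at $t_0$. This sequence is controlled from $t_0$, and $\limsup_N\|\Psi_t^M-\Psi_t\|\lesssim M^{-1/2}$. Along a subsequence, Proposition \ref{extract} provides its Wigner measures $\mu_t^M$. With $M'$ from Proposition \ref{adiab}, we claim that
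\begin{equation}\label{second}
\int\|J_tz\|^4\,d\mu_t^M\le M'^2,\qquad t_0\le t\le t_1 .
\end{equation}
By that proposition, the vectors $\Xi=1(h_t\le M')\Psi^M_t$ also have the Wigner measure $\mu_t^M$. Let $0\le b\le J_t^2$ be an operator of finite rank with range in $C_0^\infty$, and put $\hat b=N^{-1}\sum_ib_i$. Decompose
\[
h_t=h^\flat+N^{-1}J_{t,1}^2+4t^2N^{-2}\sum_{j\ge2}W_N(x_{1j}).
\]
The operator $h^\flat$ commutes with $b_1$ and dominates $N^{-1}\sum_{j\ge2}b_j$. The other two terms contribute $O(1/N)$ to $\la b_1\Xi,h_t\Xi\ra$, because $\|J_t^2b\|$, $\|W_N(x_{12})^{1/2}b_1\|$ and $\|W_N(x_{12})^{1/2}\Xi\|$ are bounded. By symmetry,
\[
\la\Xi,b_1b_2\Xi\ra\le\Re\la\hat b\,\Xi,h_t\Xi\ra+o(1)\le M'\|\hat b\,\Xi\|+o(1).
\]
In the limit this gives $\int\la z,bz\ra^2d\mu^M_t\le M'^2$. Take $b=\sum_{l\le L}|J_t\cdot\zeta_l\ra\la J_t\cdot\zeta_l|$, where $(\zeta_l)\subset C_0^\infty$ is an orthonormal basis of $L^2(\R^3;\mathbb C^3)$. Letting $L\to\infty$ proves \eqref{second}.

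By Theorem \ref{super}, the $\mu_t^M$ are the marginals of a measure on distributional solutions of \eqref{gp} on $[t_0,t_1]$. By \eqref{second} and \eqref{hardy}, almost all of these solutions lie in $L^4_tL^6$ and start in $\cY_{t_0}$. They are therefore orbits of $\Phi$, and $\mu^M_{t_1}=\Phi(t_1,t_0)_\sharp\mu_{t_0}^M$. By Lemma \ref{wigner}(iii), $\mu^M_t\to\mu_t$ in total variation as $M\to\infty$.
\end{proof}

\begin{prop}\label{L4}
For $0<\tau\le1$ and $y\in\R^3$,
\[
\int_\tau^{2\tau}t\int\!\!\int_{|x-y|<1}|z|^4\,dx\,d\mu_t(z)\,dt\le C\la y\ra\,\tau^{\varepsilon_0}.
\]
\end{prop}
\begin{proof}
Let $D=\{|x-y|<1\}$. Consider a finite sum
\[
\zeta(t,z)=\sum_\alpha\theta_\alpha(t)\,\beta_\alpha(z)\,\la\eta_\alpha,z\ra\la\eta'_\alpha,z\ra\,\zeta_\alpha .
\]
Here $\theta_\alpha\in C_0^\infty((\tau,2\tau))$, $\eta_\alpha,\eta_\alpha'\in C_0^\infty(\R^3)$, $\zeta_\alpha\in C_0^\infty(D)$, and the $\beta_\alpha$ are phase invariant cylindrical polynomials. With the operators $\hat\beta_\alpha$ of Appendix \ref{appA}, put
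\[
\Theta_t(x_2,\dots,x_N)=\sum_\alpha\theta_\alpha(t)\,\zeta_\alpha(x_2)\,\big(\la\eta_\alpha\otimes\eta_\alpha'|\,\hat\beta_\alpha\Psi_t\big)(x_3,\dots,x_N),
\]
where the bra acts on the first two variables. Lemma \ref{wigner}(ii) gives $\|\Theta_t\|^2\to\int\|\zeta(t,z)\|^2d\mu_t$.

Let $\xi\in C_0^\infty$ satisfy $0\le\xi\le1$ and $\xi=1$ on $D$. Then
\[
|\la\xi\otimes\Theta_t,W_N(x_{12})\Psi_t\ra|\le\|\Theta_t\|\,F_y(t).
\]
Expand the operators $\hat\beta_\alpha$ on the left. The terms whose particle indices are distinct and larger than $2$ have the form $I_{B,2}$. The others contribute $O(1/N)$. Propositions \ref{conv} and \ref{layer} yield
\[
\kappa\,\Big|\iint\la\zeta(t,z),z^2\ra\,d\mu_t\,dt\Big|\le\big(C\la y\ra\tau^{\varepsilon_0}\big)^{1/2}\Big(\iint\|\zeta(t,z)\|^2d\mu_t\,\frac{dt}t\Big)^{1/2}.
\]
By the Stone--Weierstrass theorem and averaging over phases, our sums are dense among the square integrable $L^2(D)$-valued functions with $\zeta(t,e^{i\theta}z)=e^{2i\theta}\zeta(t,z)$. By \eqref{fatou} we may therefore take $\zeta=t\,1_Dz^2$.
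\end{proof}

\subsection{Weak--strong uniqueness}
\begin{prop}\label{ws}
Let $z$ be a regularizing solution with $\varphi=z(0)\in H^1$ and $\|z(t)\|=\|\varphi\|$ for all $t$. Then $z(t)=\Phi(t,0)\varphi$.
\end{prop}
\begin{proof}
Constants may depend on $z$. By \eqref{reg} and lower semicontinuity, $x\varphi\in L^2$. Let $P_K$ be a smooth cutoff to frequencies at most $K$. We have $\|z(t)-\varphi\|^2=2\Re\la\varphi,\varphi-z(t)\ra$. The function $\xi=\chi(\cdot/L)P_L\varphi$ is within $O(1/L)$ of $\varphi$ in $L^2$, and its norms in \eqref{holder} are polynomial in $L$. Optimizing in $L$ gives, for some $\varepsilon'>0$,
\begin{equation}\label{rate}
\|z(t)-\varphi\|\lesssim t^{\varepsilon'},\qquad0\le t\le1 .
\end{equation}

\noindent{\bf Smooth comparison solutions.} For dyadic $K\ge2$ put
\[
u(t)=\Phi(t,0)P_K\varphi,\qquad c_K=K^{-1}\|P_K\varphi\|_{H^2}+K\|\varphi-P_K\varphi\|+K^{-1}.
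\]
Since $\varphi\in H^1$, Plancherel's theorem gives $\sum_Kc_K^2<\infty$. Hence
\begin{equation}\label{env}
\liminf_{K\to\infty}c_K^2\log K=0 .
\end{equation}
On $[0,1]$, the norms $\|u\|_{L^\infty_tH^1}$, $\|u\|_{L^2_tL^\infty}$ and $\|J_tu\|_{L_t^\infty L^2}$ are bounded uniformly in $K$. The bound $\||u|^2u\|_{H^2}\lesssim\|u\|_\infty^2\|u\|_{H^2}$ and Gronwall's lemma give $\|u(t)\|_{H^2}\lesssim Kc_K$. Therefore
\[
\|u(t)\|_\infty^2\lesssim\|u(t)\|_{H^1}\|u(t)\|_{H^2}\lesssim Kc_K,\qquad\|\partial_tu\|\lesssim K .
\]
Let $v=z-u$, $\rho=c_K/K$ and $\tau=K^{-A}$. If the constant $A$ is large enough, \eqref{rate} implies $\|v(\tau)\|\lesssim\rho$.

The difference satisfies
\[
i\partial_tv=-\Delta v+\kappa|v|^2v+e,\qquad|e|\lesssim|u||v|^2+|u|^2|v| .
\]
Put $\mathcal E(t)=\int_\tau^t\|u\|_\infty\|v\|_4^2\,ds$. Since $\|e\|\lesssim\|u\|_\infty\|v\|_4^2+\|u\|_\infty^2\|v\|$, Gronwall's lemma gives
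\begin{equation}\label{gron}
\sup_{[\tau,t]}\|v\|+\int_\tau^t\|e\|\,ds\lesssim\rho+\mathcal E(t),\qquad\tau\le t\le1 .
\end{equation}

\noindent{\bf A Morawetz estimate for the difference.} We apply the computation \eqref{virial} to the two-particle function $\Theta=v\otimes v$, with $G=d_r(x_{12})$ and the potential $\kappa|v(x_1)|^2+\kappa|v(x_2)|^2$. We may compute with Schwartz solutions, since the resulting inequality is stable under convergence in $\cY_\tau$. After an integration by parts, the potential term equals
\[
2\kappa\iint(\Delta d_r)(x_{12})\,|v(x_1)|^4|v(x_2)|^2\ge0 .
\]
We have $M_G=\la\Theta,\mathcal A\Theta\ra$ with $\mathcal A=G-X\cdot\nabla G+\nabla G\cdot J_t+it\Delta G$. By \eqref{hardy} and the bound $\|J_tv\|\lesssim1$, we get $\|\mathcal A\Theta\|\lesssim\|v\|$. Thus $|M_G|\lesssim\|v\|^3$, and the source $e\otimes v+v\otimes e$ adds $O(\|v\|^2\|e\|)$ to $M_G'$. Letting $r\to0$ and using \eqref{gron}, we find
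\[
\int_\tau^ts\,\|v\|_4^4\,ds\lesssim(\rho+\mathcal E(t))^3 .
\]
The Cauchy--Schwarz inequality now gives
\[
\mathcal E(t)\le C\,(Kc_K\log K)^{1/2}\,(\rho+\mathcal E(t))^{3/2}.
\]
As long as $\mathcal E\le\rho$, the right side is at most $C'(c_K^2\log K)^{1/2}\rho$. By \eqref{env} and continuity, $\mathcal E(1)\le\rho$ along a sequence $K\to\infty$. Along this sequence $\|z(1)-\Phi(1,0)P_K\varphi\|\to0$. Hence $z(1)=\Phi(1,0)\varphi$, and the two orbits of $\Phi(t,1)$ coincide.
\end{proof}

\subsection{End of the proofs}
\begin{proof}[Proof of Theorem \ref{main}]
(i) Take the subsequence of Proposition \ref{extract}. Let $z(1)$ have law $\mu_1$, and put $z(t)=\Phi(t,1)z(1)$ for $t>0$. By Proposition \ref{transport}, $z(t)$ has law $\mu_t$.

By \eqref{fatou} and \eqref{pcl}, $\sup_{t>0}\|J_tz(t)\|$ is finite almost surely. Multiply the bound of Proposition \ref{L4} by $\tau^{-\varepsilon_0/2}\la y\ra^{-6}$, and sum over dyadic $\tau$ and $y\in\Z^3$. This shows that \eqref{reg} holds almost surely with $\varepsilon=\varepsilon_0/2$. By \eqref{holder}, the weak limit $z(0)$ exists. Its law is $\mu_0$, because $\mu_t$ is continuous at $t=0$. We take for $\PP$ the law of the path $z$.

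(ii) Almost surely $1=\|z(0)\|\le\|z(t)\|\le1$, by weak lower semicontinuity and conservation of mass for $t>0$. Proposition \ref{ws} then gives $\mu_t=\Phi(t,0)_\sharp\mu_0$. This does not depend on the subsequence, so the whole sequence converges. If $t_N\to t$, then $\gamma_N^{(k)}(t_N)$ converges weakly-$*$ to the stated limit, which has trace one. Hence it converges in trace norm, and this gives local uniformity. Negative times follow by complex conjugation.
\end{proof}

\begin{proof}[Proof of Corollary \ref{generic}]
Let $\psi\in\mathcal X\cap H^1$ and $n\ge1$, and write $P_\psi(t)$ for the projection on $\Phi(t,0)\psi$. There is $r(\psi,n)>0$ such that, for all large $N$, the conditions
\[
\|x_1\Psi^{(N)}\|\le n,\qquad\Tr|\gamma_N^{(1)}(0)-P_\psi(0)|\le r(\psi,n)
\]
imply $\Tr|\gamma^{(1)}_N(t)-P_\psi(t)|\le1/n$ for $t\in[0,n]$. Otherwise some sequence of states would contradict Theorem \ref{main}(ii).

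The set $\mathcal O_n=\bigcup_\psi\{\varphi\in\mathcal X:\|\varphi-\psi\|<r(\psi,n)/4\}$ is open and dense. The sets $\{\varphi\in\mathcal X:\|\varphi\|_{H^{1/n}}\le n\}$ are closed and nowhere dense. We remove them from $\bigcap_n\mathcal O_n$ and call the result $\mathcal G$.

Let $\varphi\in\mathcal G$, and for each $n$ choose a corresponding $\psi_n$. Every sequence which satisfies \eqref{var} and condenses on $\varphi$ obeys, for all large $n$,
\[
\limsup_N\sup_{t\in[0,n]}\Tr|\gamma_N^{(1)}(t)-P_{\psi_n}(t)|\le1/n .
\]
Such sequences exist, for instance $\varphi^{\otimes N}$. So $P_{\psi_n}(t)$ converges locally uniformly to a continuous family $P(t)$ of rank one projections, and $\gamma_N^{(1)}(t)\to P(t)$ for every such sequence. By \eqref{wig}, also $\gamma_N^{(k)}(t)\to P(t)^{\otimes k}$.

Under the measure $\PP$ of Theorem \ref{main}(i), almost every path satisfies $|z(t)\ra\la z(t)|=P(t)$ at all rational times. By continuity it does so at all times. We choose one such path and adjust its constant phase so that $z(0)=\varphi$.
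\end{proof}

\appendix
\section{Wigner measures}\label{appA}
A phase invariant cylindrical polynomial $\beta$ is a linear combination of products $\prod_l\la z,b^lz\ra$, with $b^l=|\xi_l\ra\la\eta_l|$. We fix such a representation and define $\hat\beta$ by replacing each factor with $N^{-1}\sum_ib^l_i$.

\begin{lm}\label{wigner}
Let $\Psi^{(N)}$ have the unique Wigner measure $\mu$.
\begin{itemize}
\item[(i)] If $b\ge0$ is self-adjoint on $L^2(\R^{3k})$, then $\int\|b^{1/2}z^{\otimes k}\|^2d\mu\le\liminf_N\|b^{1/2}\Psi^{(N)}\|^2$.
\item[(ii)] If $B$ is compact on $L^2(\R^{3k})$, $k\ge0$, then
\[
\la\hat\beta_1\Psi^{(N)},B\hat\beta_2\Psi^{(N)}\ra\to\int\overline{\beta_1}\beta_2\,\la z^{\otimes k},Bz^{\otimes k}\ra\,d\mu .
\]
\item[(iii)] If $\Xi^{(N)}$ has the unique Wigner measure $\mu'$, then $\|\mu-\mu'\|_{TV}\le2\limsup_N\|\Psi^{(N)}-\Xi^{(N)}\|$.
\end{itemize}
\end{lm}
\begin{proof}
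For (i), write the form of $b$ as an increasing limit of forms of finite rank and use \eqref{wig}. For (ii), expand the sums. Terms with a repeated particle index, or with an index at most $k$, contribute $O(1/N)$. The others converge by \eqref{wig}. For (iii), let $|\beta|\le1$ on $\B$. We have
\[
|\la\Psi,\hat\beta\Psi\ra-\la\Xi,\hat\beta\Xi\ra|\le\|\Psi-\Xi\|\big(\|\hat\beta\Psi\|+\|\hat\beta^*\Xi\|\big),
\]
and by (ii) the last factor has a limit not larger than $2$. The Stone--Weierstrass theorem and phase invariance finish the proof.
\end{proof}

\section{The continuity equation}\label{appB}
We use the superposition principle of Ambrosio and Trevisan \cite[Theorem 7.1]{AT}. Let $(\nu_t)$ be a weakly continuous family of probability measures on $\R^\infty$, defined on a bounded time interval. Suppose that it solves the continuity equation, tested against smooth cylindrical functions, for a Borel vector field $(c^i)$ with $\iint|c^i|\,d\nu_t\,dt<\infty$ for each $i$. The principle states that the $\nu_t$ are the marginals of a probability measure on continuous curves, whose components are absolutely continuous and solve $\dot\gamma^i=c^i(t,\gamma)$.

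\begin{thm}\label{super}
Let $(\mu_t)_{t\in[t_0,t_1]}$ be a weakly continuous family of probability measures on $\B$ which satisfies \eqref{liou} and $\iint\|z\|_4^4\,d\mu_t\,dt<\infty$. Then the $\mu_t$ are the marginals of a probability measure on $C([t_0,t_1];\B)$ which is carried by distributional solutions of \eqref{gp}.
\end{thm}
\begin{proof}
Let $(\xi_i)$ be a dense sequence in $C_0^\infty(\R^3)$. The real and imaginary parts of the $\la\xi_i,z\ra$ embed $\B$ as a compact subset of $\R^\infty$. In these coordinates, the components of the vector field in \eqref{liou} are bounded by $C_i(1+\|z\|_4^2)$. Polynomials are dense in $C^1$ on bounded sets, so \eqref{liou} extends to smooth cylindrical functions. The principle therefore applies. Almost every curve stays in the image of $\B$, belongs to $L^4_{t,x}$, and solves \eqref{gp} tested against each $\xi_i$.
\end{proof}

\end{document}
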